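\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cl}{clip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\M}{\mathcal M}
\newcommand{\err}{\mathsf e}

\title[Hyperuniformity of activated random walk]{Hyperuniformity of activated random walk and the scaling limit of its odometer in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

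\begin{document}

\begin{abstract}
By \cite{CHR,CJR}, odometers of divisible sandpiles with random masses converge to bi-Laplacian and fractional Gaussian fields. Those results rest on the linearity of the model. We consider activated random walk, a nonlinear stochastic sandpile, in dimension $d\in\{2,3\}$ at any sleep rate. We prove that its stationary state on a cube of side $n$ is hyperuniform: the number of particles has variance $O(n^{d-\delta})$ for some $\delta>0$. This is the finite-volume form of a conjecture of Levine and Silvestri. We also prove that near the stationary density its odometer agrees with that of the divisible sandpile to below the central limit scale, and we deduce its convergence to the bi-Laplacian field. The main tool is a monotone rearrangement of the instruction stacks under which adding particles has a deterministic effect.
\end{abstract}

\maketitle

\section{Introduction}

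Sandpiles were proposed in \cite{BTW} as examples of self-organised criticality. The most tractable one is the divisible sandpile \cite{LP}, in which each site keeps a fixed amount of mass and shares the rest equally among its neighbours. Its \emph{odometer}, the total mass emitted by each site, is a random interface when the initial masses are random. For independent masses at critical density and $d\le3$, this interface fluctuates on the scale $n^{2-d/2}$ in a system of side $n$ \cite{LMPU}, and it converges to the bi-Laplacian field \cite{CHR}. Chiarini, Jara and Ruszel \cite{CJR} obtained a family of fractional Gaussian fields by making the redistribution long-range. In all these results the final configuration is constant, so the odometer solves a linear equation.

It is natural to ask whether such limits also describe sandpiles whose critical state is random. The standard example is \emph{activated random walk} (ARW), see \cite{Rolla}. Active particles perform independent simple random walks at rate one. A particle that is alone falls asleep at rate $\lambda$, and it wakes up when another particle arrives. Particles that leave a finite set $V$ are removed. Adding particles one at a time, and waiting after each addition until all are asleep, defines a Markov chain with a stationary law $\pi_V$.

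The Laplacian of the ARW odometer is, up to a martingale term, the final configuration minus the initial one. The Gaussian field generated by the initial configuration therefore survives unchanged only if the final configuration fluctuates less than independent particles do. This property is called \emph{hyperuniformity}. It has been observed numerically in stochastic sandpiles \cite{HL}, and it is predicted for $d<4$ by the mapping to the depinning of an elastic interface \cite{LDW,Wiese}. For ARW it was conjectured by Levine and Silvestri \cite[Conjecture~26]{LS}. In the finite-volume form of \cite{LL,JJM}, the conjecture says that the variance of the number of particles grows more slowly than the volume.

The rigorous results that we know concern other graphs. On an interval, the stationary density converges to the critical one \cite{HJJ}, and is close to it on all but the shortest subintervals \cite{JJM}; hyperuniformity is left open there. On the complete graph the fluctuations were determined in \cite{JKM}. The closest result on odometers is \cite{BP}, which compares the divisible sandpile with the parking process, where a settled particle never moves again.

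In this paper we prove hyperuniformity, with a power saving, for $d=2,3$ and every sleep rate. Theorem~\ref{thm:main} bounds the potential of the stationary configuration, and Theorem~\ref{thm:var} bounds the variance of the number of particles. Theorem~\ref{thm:comp} compares the odometers of ARW and of the divisible sandpile for an arbitrary active initial configuration. Theorem~\ref{thm:limit} gives the bi-Laplacian limit.

The idea is the following. Suppose that the fluctuations gain no power over the central limit scale. Resampling the instructions in a block can be compensated by removing a few particles, and removing particles amounts to shifting the instruction stacks. Such shifts become invisible once an observable is rearranged monotonically in each coordinate. The rearranged observable then has bounded Efron--Stein energy at all scales, which forces the contribution of a block to be nearly Gaussian at most scales. But a large \emph{deficit} of particles is much rarer than a Gaussian deviation, because the odometer stops at the first stable function and has many independent chances to do so. The two facts are compatible only if the Gaussian is degenerate.

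The rearrangement is the compression technique of discrete isoperimetry, see \cite{BL}. Our regularity estimate follows the blow-up method of \cite{AL,Simon}, and gluing local supersolutions is standard in nonlinear homogenisation \cite{CSW}. Averaging over an auxiliary random shift is in the spirit of \cite{BKS}. A union bound over boundary data was used for ARW on an interval in \cite{JJM}.

Section~\ref{sec:def} defines the models, Section~\ref{sec:res} states the results and their limitations, and Section~\ref{sec:proofs} contains the proofs.

\section{Notation and definitions}\label{sec:def}

Throughout, $d\in\{2,3\}$ and $\lambda\in(0,\infty)$ are fixed, and
\[
\zeta:=2-\tfrac d2\in\{1,\tfrac12\},\qquad \Lambda_n:=\{1,\dots,n\}^d .
\]
A set has \emph{size at most $n$} if it lies in a translate of $\Lambda_n$. We write $\partial V$ for the outer boundary of $V$ and $V^+=V\cup\partial V$. Distances are in $\ell^\infty$, $\|\cdot\|$ is the supremum norm, $\|\cdot\|_R$ is its restriction to $R$, and $\langle f,g\rangle=\sum_xf(x)g(x)$. Constants $c,C>0$ depend only on $d$ and $\lambda$ unless we indicate otherwise.

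\subsection{Potentials and the divisible sandpile}
Let $\Delta f(x)=\frac1{2d}\sum_{y\sim x}(f(y)-f(x))$, and let $\nabla^2$ be the continuum Laplacian. For finite $V$, the function $G_Vf$ solves $-\Delta G_Vf=f$ in $V$ and vanishes outside. The function $H_Vb$ is harmonic in $V$ and equals $b$ outside. We use standard random walk estimates freely \cite{Lawler}. For instance, $G_V1\le Cn^2$ and $G_V(x,y)\le C\log n$ if $V$ has size at most $n$ and $n\ge2$.

The odometer of the divisible sandpile on $V$, with initial masses $s$ and capacity $\rho$, is the least $v\ge0$ that vanishes off $V$ and satisfies $s+\Delta v\le\rho$ on $V$. Equality holds where $v>0$.

\subsection{Activated random walk}
We use the sitewise representation \cite{Rolla}, counting jumps only. The \emph{stack} at $x$ consists of uniform neighbours $I_x(k)$ of $x$, $k\ge1$, and Bernoulli$(\frac\lambda{1+\lambda})$ marks $\mathfrak c_x(k)$, $k\ge0$. All are independent. The mark $\mathfrak c_x(k)$ records whether a sleep instruction lies between jumps $k$ and $k+1$. For $v:\Z^d\to\N_0$ put
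\[
\Delta_\omega v(x):=\sum_{y\sim x}\#\{k\le v(y):I_y(k)=x\}-v(x).
\]
Given an integer configuration $s$, possibly with negative entries, call $v$ \emph{stable at $x$} if
\[
s(x)+\Delta_\omega v(x)\le\mathfrak c_x(v(x)).
\]
Lowering $v$ at sites other than $x$ preserves stability at $x$. Hence the minimum of two stable functions is stable, and for $b:\Z^d\to\N_0$ there is a least function $u[V,s,b]\ge0$ that is stable on $V$ and equals $b$ off $V$. It has three properties that we use constantly.
\begin{itemize}
\item It is nondecreasing in $s$ and $b$.
\item It lies below every function that is stable on $V$ and at least $b$ off $V$.
\item If $u=u[V,s,b]$ and $R\subset V$, then $u=u[R,s,u]$.
\end{itemize}

For $s\ge0$, the least action principle says that $u=u[V,s,0]$ is the \emph{odometer} of ARW on $V$ started from $s(x)$ active particles at each $x$. The final configuration is $\eta=s+\Delta_\omega u\in\{0,1\}^V$. If $s\ge1$ on $V$, then $\eta$ has the stationary law $\pi_V$, whatever $s$ is. This is the exact sampling theorem of Levine and Liang \cite[Theorem~1 and its proof]{LL}. It remains true for any deterministic $b$, since the inflow from $\partial V$ is independent of the stacks in $V$.

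\section{Results}\label{sec:res}

\subsection{Hyperuniformity of the stationary state}

\begin{theorem}\label{thm:main}
There are $\rho_*\in[0,1]$, $\delta\in(0,\zeta)$ and $c>0$ such that, for every $V$ of size at most $n$ and every $t>0$,
\[
\pi_V\Big(\|G_V(\eta-\rho_*)\|>t\,n^{2-\frac d2-\delta}\Big)\le2e^{-ct}.
\]
\end{theorem}

For independent variables on a cube the same norm is of order $n^{2-d/2}$. In the language of depinning, the theorem says that the roughness exponent is strictly below the Larkin value $2-d/2$. Summation by parts shows that $\sum_xf(x/n)(\eta(x)-\rho_*)$ is of order at most $n^{d/2-\delta}$ under $\pi_{\Lambda_n}$, for every $f\in C_c^2((0,1)^d)$. In particular $\rho_*$ is the limiting stationary density. The next theorem includes the particles near the boundary.

\begin{theorem}\label{thm:var}
There is $\delta'>0$ such that
\[
\Var_{\pi_{\Lambda_n}}\Big(\sum_{x\in\Lambda_n}\eta(x)\Big)\le Cn^{d-\delta'}\qquad\text{for all }n.
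\]
\end{theorem}

\subsection{Scaling limit of the odometer}

\begin{theorem}\label{thm:comp}
Let $V$ have size at most $n$, $n\ge2$, and let $s:V\to\N_0$. Let $u$ be the ARW odometer of $s$, and $v$ the divisible sandpile odometer of $s$ with capacity $\rho_*$. With probability at least $1-Cn^{-10}$,
\[
\|u-v\|\le3\Big(n^{2-\frac d2-\delta}+\|G_V(s-\rho_*)\|^{1/2}\Big)\log^2n .
\]
\end{theorem}

Let $\Xi=(-\nabla^2)^{-1}\mathcal W$, where $\mathcal W$ is white noise on $[0,1]^d$ and the inverse has Dirichlet boundary conditions. This bi-Laplacian field is a continuous function for $d\le3$.

\begin{theorem}\label{thm:limit}
Let $(s(x))_{x\in\Lambda_n}$ be i.i.d.\ in $\N_0$, with mean $\rho_*+\epsilon_n$, variance tending to $\sigma^2$, and each moment bounded uniformly in $n$. Assume that $n^{-d/2}\ll\epsilon_n\ll n^{2-d}\log^{-4}n$. Then the ARW odometer $u_n$ on $\Lambda_n$ satisfies
\[
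n^{\frac{d-4}2}\big(u_n-\epsilon_nG_{\Lambda_n}1\big)(\lceil n\,\cdot\,\rceil)\longrightarrow2d\sigma\,\Xi
\]
in law, for the uniform norm on $[0,1]^d$.
\end{theorem}

\begin{remark}
The proof gives no value for $\delta$, and we do not identify $\rho_*$ with the critical density on $\Z^d$. In \cite{LS} the conjecture is phrased for a conjectural infinite-volume limit of $\pi_V$, which we do not treat. For the long-range kernels of \cite{CJR} we expect the same theorems whenever $d<2\min\{\alpha,2\}$, with fractional Gaussian limits, but we do not prove this.
\end{remark}

\section{Proofs}\label{sec:proofs}

\subsection{Comparison with the linear problem}
For $\rho\in\R$ write
\[
Z_V:=G_V(\rho-\eta),\qquad\eta\sim\pi_V .
\]
We will need an integer configuration of density $\rho$. Let $s_\rho=2d\,\Delta\lfloor\rho x_1^2/2\rfloor$. Then $s_\rho-\rho$ is the Laplacian of a function bounded by $2d$, so $\|G_V(s_\rho-\rho)\|\le4d$ for every $V$.

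The noise of the jumps is $\M(v)=\Delta_\omega v-\Delta v$. For finitely supported $f$,
\[
\langle f,\M(v)\rangle=\sum_y\sum_{k\le v(y)}\big(f(I_y(k))-\E f(I_y(k))\big).
\]
Call a random function $\tau$ with countably many values a \emph{stopping point} if $\{\tau=v\}$ is determined by the marks and by the $I_y(k)$ with $k\le v(y)$. Each $u[V,s,b]$ is one. For two stopping points,
\begin{equation}\label{eq:mart}
\P\big(|\langle f,\M(\tau)-\M(\tau')\rangle|>z,\ \|\tau-\tau'\|\le A\big)\le4\exp\Big(-\frac{cz^2}{A\langle f,-\Delta f\rangle}\Big).
\end{equation}
Indeed, tilt the law of each $I_y(k)$ by $e^{\theta f}$. The probabilities of the events $\{\tau=v\}$ under the tilted law sum to at most one, so the likelihood ratio stopped at $\tau$ has mean at most one. Hoeffding's lemma and Chernoff's bound give \eqref{eq:mart}, with prefactor $2$, when $\tau'=0$. Conditioning on $\tau'$ gives the case $\tau'\le\tau$. In general, compare both with the stopping point $\tau\vee\tau'$. The same bound holds for $\M_B$, the contribution to $\M$ of the stacks in a set $B$.

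\begin{lemma}\label{lem:couple}
Let $V$ have size at most $n$, $n\ge2$, let $s,b$ be deterministic and put $u=u[V,s,b]$. Suppose that the \emph{linear solution} $\psi=H_Vb+G_V(s-\rho)$ satisfies $\|\psi\|_{V^+}\le A$. The stacks in $V^+$ can be coupled with a copy of $Z_V$ and a function $\err$ so that $\tilde u=\psi+Z_V+\err$ satisfies $\tilde u\le u$, with equality whenever $\tilde u\ge0$ on all of $V$. Moreover,
\begin{align}
\P\big(\|Z_V\|\le A,\ \|\err\|>z\big)&\le Cn^de^{-cz^2/(A\log n)}\qquad(0<z\le A),\label{eq:err1}\\
\P\big(\|Z_V\|\vee\|\err\|\le A,\ |\langle\mu,\err\rangle|>z\big)&\le4e^{-cz^2/(A\langle\mu,G_V\mu\rangle)}\qquad(z>0,\ \mu\in\R^V).\label{eq:err2}
\end{align}
In particular, if $\psi\ge2z$ on $V$, then
\begin{equation}\label{eq:local}
\P(\|u-\psi\|>2z)\le\P(\|Z_V\|>z)+Cn^de^{-cz^2/(A\log n)}.
\end{equation}
\end{lemma}

\begin{proof}
Choose $m\in\N$ with $s+m\ge1$ on $V$. Using a family of stacks $\omega^*$, move $m$ particles from each site until they leave $V$, ignoring the marks. Their odometer $h$ is a stopping point that does not depend on the marks. So the stacks above $h$ have the original law, and we take them as the stacks that define $u$.

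Let $u^*=u[V,s+m,b]$, computed in $\omega^*$. Its final configuration $\eta$ has law $\pi_V$. Put $\tilde u=u^*-h$. A function $v\ge0$ is stable for $s$ in the shifted stacks exactly when $v+h$ is stable for $s+m$ in $\omega^*$. This proves the relation between $\tilde u$ and $u$.

Subtracting $0=m+\Delta_{\omega^*}h$ from $\eta=s+m+\Delta_{\omega^*}u^*$ gives the stated form of $\tilde u$, with $\err=G_V(\M(u^*)-\M(h))$. If $\|Z_V\|\le A$, then $\|u^*-h\|_{V^+}\le2A+\|\err\|$. Thus \eqref{eq:mart} with $f=G_V\mu$ gives \eqref{eq:err2}. For \eqref{eq:err1}, apply it with $f=G_V(x,\cdot)$ on each event $\{2^iz<\|\err\|\le2^{i+1}z\}$, and sum over $x\in V$ and $i\ge0$.
\end{proof}

\subsection{Reduction to a sequence of scales}\label{sec:record}
Let $\|X\|_*=\inf\{a>0:\E e^{\|X\|/a}\le2\}$. For $r$ a power of two, put
\[
a(r):=\min_{\rho\in\R}\ \max_{V\text{ of size}\le r}\|Z_V\|_*,
\]
and let $\rho_r$ be a minimiser. The triangle inequality for $V=\Lambda_r$ gives
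\begin{equation}\label{eq:rho}
|\rho_r-\rho_{2r}|\le Ca(2r)r^{-2}.
\end{equation}
If $a(r)\le Cr^{\zeta-\delta}$ for some $\delta>0$, then $\rho_r$ converges at rate $r^{\zeta-\delta-2}$, and Theorem~\ref{thm:main} follows.

\emph{Until the end of Subsection~\ref{sec:end} we assume that no such $\delta$ exists.} Choose scales at which $a(r)r^{\gamma-\zeta}$ sets a record, for smaller and smaller $\gamma>0$. This gives powers of two $L\to\infty$ and exponents $\gamma=\gamma_L\to0$ such that
\[
a:=a(L)\ge L^{\zeta-\gamma},\qquad a(r)\le a\,(r/L)^{\zeta-\gamma}\quad(r\le L).
\]
We fix $\rho=\rho_L$ and $b_0=2d\lceil a\log L\rceil$. By \eqref{eq:rho}, every $V$ of size at most $r\le L$ satisfies
\begin{equation}\label{eq:exp}
\P(\|Z_V\|>xa)\le2\exp\big(-cx(L/r)^{\zeta-\gamma}\big).
\end{equation}
Limits and $o(\cdot)$ refer to $L\to\infty$ with all other parameters fixed. We will work with odometers of height about $b_0$. By Lemma~\ref{lem:couple}, these equal $\psi+Z_V+o(a)$ with probability $1-o(1)$.

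\subsection{Tail estimates}

\begin{proposition}\label{prop:tails}
\textup{(a)} For large $L$, every $V$ of size at most $L$ satisfies $\P(\|Z_V\|>xa)\le Ce^{-3x}$ for all $x>0$.

Moreover, for $\theta\in(0,1]$ and $t,M\ge1$, with maxima over sets of size at most $\theta L$,
\begin{align*}
\textup{(b)}\qquad&\limsup_L\max_V\P\big(\|Z_V\|>ta\theta^\zeta\big)\le Ce^{-ct^2},\\
\textup{(c)}\qquad&\limsup_L\max_V\P\big(\max Z_V>ta\theta^\zeta\big)\le C_Me^{-Mt^2}.
\end{align*}
\end{proposition}

Part (c) says that deficits are rarer than Gaussian deviations. All three parts use the following coarse-graining.

Fix an integer $K\ge2$, let $V\subset\Lambda_r$ with $r$ large, and put $\ell=\lfloor r/3K\rfloor$. Cover $\Lambda_r$ by a grid of $(4K)^d$ cubes of side $\ell$, called \emph{cells} and indexed by $z$. Let $R_z$ be the concentric cube of side $3\ell$. The cells split into $5^d$ classes within which the sets $R_z^+$ are disjoint.

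Measure lengths in units of $\ell$. Let the $\varphi_z$ be translates of one smooth bump with values in $[0,1]$, equal to one near $R_z$. For $g=(g_z)\ge0$, let $\Phi_g$ solve $-\frac1{2d}\nabla^2\Phi_g=\sum_zg_z\varphi_z$ in a ball $\mathcal O$ of radius $CK$ containing all their supports, with zero boundary values. H\"older's inequality and elliptic regularity give
\begin{equation}\label{eq:Phi}
0\le\Phi_g\le CK^{2-4d/7}\|g\|_{\ell^{7/4}},\qquad\|K^{-2}\Phi_g(K\,\cdot)\|_{W^{2,2}}\le CK^{-d/2}\|g\|_{\ell^2}.
\end{equation}
Since $d\le3$, the space $W^{2,2}$ embeds in $C^{1/2}$. By Birman and Solomyak \cite{BS}, its unit ball has an $\epsilon$-net in the uniform norm with at most $\exp(C\epsilon^{-d/2})$ elements. So $\{\Phi_g:0\le g\le1\}$ has a $1$-net with at most $C^{K^d}$ elements.

There is a constant $c_0\in(0,1]$ with the following property. Let $g\ge1/K$ range over a bounded set, let $m\ge g_z$, and put $\beta=(\Phi_g+m)\1_V$. Then, for large $r$,
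\begin{equation}\label{eq:drop}
H_{R_z\cap V}\beta\le\beta-c_0g_z\qquad\text{at the sites of $V$ in cell }z.
\end{equation}
To see this, let $T_1,T_2$ be the exit times of random walk from $R_z$ and $V$. By optional stopping, $\beta-H_{R_z\cap V}\beta\ge\frac12g_z\ell^{-2}\E[T_1\wedge T_2]+m\P(T_2\le T_1)$. It remains to note that $c\ell^2\le\E T_1\le\E[T_1\wedge T_2]+C\ell^2\P(T_2\le T_1)$.

\begin{lemma}\label{lem:coarse}
Let $\rho$ be arbitrary, $\tau\ge C$, $h>0$, and $r\ge r_0(K,\tau)$. Let $\phi(x)$ be the maximum of $\P(\|Z_R\|>x)$ over sets $R$ of size at most $r/K$. For $V$ of size at most $r$,
\[
\P\big(\tau h\le\|Z_V\|\le2\tau h\big)\le\tau C^{K^d}\sum_{\mathbf n}\prod_{z:\,n_z\ge C}\phi(cn_zh)^c+C_{K,\tau}\,r^de^{-c_{K,\tau}h/\log r}.
\]
The sum is over integer vectors with $1\le n_z\le\tau$ and $\|\mathbf n\|_{\ell^{7/4}}\ge c\tau K^{4d/7-2}$.
\end{lemma}

\begin{proof}
We may assume $h\ge\log r$. Let $b=\lceil CK^2\tau h\rceil$ with $C$ large, and $u=u[V,s_\rho,b]$. By Lemma~\ref{lem:couple}, up to the last term of the bound, the event implies that $\tau/2\le\max w\le3\tau$ for one of the functions $w=\pm(u-b)/h$. With the same sign, put
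\[
w_z[\beta]=\pm\big(u[R_z\cap V,s_\rho,\lceil b\pm h\beta\rceil]-b\big)/h .
\]
This is nondecreasing in $\beta$, and $w\le\beta$ implies $w\le w_z[\beta]$ on $R_z\cap V$.

For $g$ with entries in $[1,\tau]$, let $m(g)=\max_V(w-\Phi_g)_+$ and $\beta_g=(\Phi_g+m(g))\1_V$, so that $w\le\beta_g$. Define
\[
T_z(g)=\max_{R_z\cap V}\Big(\int_0^1w_z[\beta_g+y\1_V]\,dy-H_{R_z\cap V}\beta_g\Big)_+ .
\]
By monotonicity, the integral over $y$ makes $T_z$ continuous. Brouwer's theorem gives a $g$ with $g_z=\min\{\tau,(T_z(g)+1)/c_0\}$ for all $z$.

Suppose that $\max g+\|\Phi_g\|\le\tau/4$. Then $m(g)\ge\max g$, and $w(x)=\beta_g(x)$ at some $x\in V$, say in cell $z$. By \eqref{eq:drop}, $w(x)\le\beta_g(x)-c_0g_z+T_z(g)=\beta_g(x)-1$, a contradiction. Hence, by \eqref{eq:Phi}, the vector $\mathbf n=\lfloor g\rfloor$ occurs in the sum.

Approximate $\Phi_{g-\mathbf n}$ from the net and round $m(g)$. This gives a function $\beta$ with $\beta_g+\1_V\le\beta\le\beta_g+4\cdot\1_V$, which, given $\mathbf n$, belongs to a deterministic list of at most $\tau C^{K^d}$ functions. Whenever $n_z\ge C$,
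\[
\max_{R_z\cap V}\big(w_z[\beta]-H_{R_z\cap V}\beta\big)\ge c_0n_z-5\ge c_0n_z/2 .
\]
For fixed $\mathbf n$ and $\beta$, each of these events is bounded by \eqref{eq:local}, and they are independent within each class of cells. So their intersection has probability at most the product of their probabilities to the power $5^{-d}$. A union bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tails}\textup{(a), (b)}]
Note that $\zeta+4d/7-2=d/14$.

For (a), fix $K$, then $\tau$ large in terms of $K$, and put $h=xa/\tau$. By \eqref{eq:exp}, for large $x$ each factor in Lemma~\ref{lem:coarse} is at most $e^{-2\nu n_z}$, where $\nu=cxK^\zeta/\tau\ge1$. Also $\sum_{n_z\ge C}n_z\ge\|\mathbf n\|_{\ell^{7/4}}-CK^d\ge c\tau K^{4d/7-2}$. So the main term is at most $C_K\exp(-cxK^{d/14})$, and the error term is smaller for large $L$. Take $K$ large and sum over dyadic multiples of $x$.

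For (b), suppose that the left side is at most $Ce^{-ct^p}$ for all $\theta$ and $t$, where $1\le p\le7/4$. By \eqref{eq:exp} this holds for $p=1$. Take $h=C_1a(\theta/K)^\zeta$ and $\tau=tK^\zeta/C_1$, with $C_1$ so large that the factors are at most $e^{-2n_z^p}$ in the limit. Since $\sum n_z^p\ge\|\mathbf n\|_{\ell^{7/4}}^p$, for large $t$ the lemma gives the bound
\[
\tau C^{K^d}\exp\big(-ct^pK^{dp/14}\big).
\]
Define $p'$ by $1/p'=1/p-1/14$, and let $K^d$ be a small multiple of $t^{p'}$. The bound becomes $Ce^{-ct^{p'}}$. Sum over dyadic multiples of $t$, using \eqref{eq:exp} to exchange the sum and the limit. Seven such steps lead from $p=1$ to $p=2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tails}\textup{(c)}]
Fix $M_1\ge1$. We take $K$ large in terms of $M_1$ only, and prove the bound $C_Ke^{-cM_1^2t^2}$. Use the cells for $r=\lfloor\theta L\rfloor$, and put $h=ta\theta^\zeta K^{-2}$ and $m=K^{7/4}$. We measure an odometer $v$ by its \emph{level} $(v-b_0)/h$, rounding prescribed heights up.

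Consider the functions $K^2/2+\Phi_g$ with $g\ge0$ and $\|g\|_{\ell^2}\le C_2M_1K^{d/2}$, where the constant $C_2$ is fixed below. By \eqref{eq:Phi} they are at most $CM_1K^2$, and they oscillate by less than $m/2$ on the support of each $\varphi_z$. Let $\mathcal N$ be a finite $\frac{c_0}{4K}$-net of this family.

\emph{Local barriers.} Let $i$ be an integer with $K^2/2-m\le im\le CM_1K^2$, and let $\beta\in\mathcal N$ satisfy $|\beta-im|\le2m$ on $R_z^+$. Let $v_{z,i,\beta}$ be the least function that is stable on $R_z$ for $s_\rho$, has level $\beta$ off $R_z$, and has level at least $(i-4)m$ on $R_z$. In units of level, put
\[
T_{z,i}=m\wedge\max_\beta\max_{R_z}\big(v_{z,i,\beta}-H_{R_z}\beta\big)_+ .
\]
This variable is determined by the stacks in $R_z^+$ below level $(i+4)m$.

Condition on the stacks below level $(i-4)m$. Then $v_{z,i,\beta}$ solves a problem in fresh stacks, in which $s_\rho$ is perturbed by the noise $\M$ accumulated below that level. By \eqref{eq:mart}, the potential of this perturbation is $o(a)$ with probability $1-o(1)$. In that case \eqref{eq:local} and part (b) bound the conditional probability of $\{T_{z,i}>x\}$ by $C_K\exp(-cx^2t^2K^{-d})+o(1)$. Split the pairs $(z,i)$ according to the class of $z$ and to $i\bmod9$. H\"older's inequality and successive conditioning give
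\[
\limsup_L\E\exp\Big(ct^2K^{-d}\sum_{z,i}T_{z,i}^2\Big)\le C_K .
\]
So, outside an event of probability $C_Ke^{-cM_1^2t^2}+o(1)$,
\begin{equation}\label{eq:few}
\sum_{z,i}T_{z,i}^2\le M_1^2K^d .
\end{equation}
Then every $T_{z,i}$ is less than $m$, and $\sum T_{z,i}\le CM_1^{3/2}K^{d+1/8}$ by Cauchy--Schwarz.

\emph{A global barrier.} Assume \eqref{eq:few}. Let $\vartheta$ be continuous with $\1_{[-1/2,1/2]}\le\vartheta\le\1_{[-1,1]}$, and put
\[
\Gamma_z(y)=\frac1K+\frac1{c_0}\sum_iT_{z,i}\,\vartheta\Big(\frac{y+K^2/2}m-i\Big).
\]
Write $\bar\Phi_z$ for the average of $\Phi$ with weight $\varphi_z$. Let $\Phi$ minimise
\[
\frac1{4d}\int|\nabla\Phi|^2-\sum_z\|\varphi_z\|_{L^1}\int_0^{\bar\Phi_z}\Gamma_z(y)\,dy
\]
over $W_0^{1,2}(\mathcal O)$. The Euler--Lagrange equation says that $\Phi=\Phi_g$ with $g_z=\Gamma_z(\bar\Phi_z)$. By \eqref{eq:few}, $\|g\|_{\ell^2}\le C_2M_1K^{d/2}$ for a suitable constant $C_2$. Comparing with the zero function,
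\[
\int|\nabla\Phi|^2\le CM_1K^{d+1}+Cm\sum_{z,i}T_{z,i}\le CM_1^{3/2}K^{d+2-1/8}.
\]
Thus $K^{-2}\Phi(K\cdot)$ is bounded in $C^{1/2}$ and its Dirichlet energy tends to zero as $K\to\infty$. For large $K$ it follows that $\|\Phi\|\le K^2/4$.

Let $\beta\in\mathcal N$ approximate $K^2/2+\Phi$. For each $z$ choose $i$ with $|\bar\Phi_z+K^2/2-im|\le m/2$, and put $v_z=v_{z,i,\beta}$. By \eqref{eq:drop} for the full cube $R_z$, on cell $z$ we have
\[
v_z\le\beta+\frac{c_0}{2K}-c_0g_z+T_{z,i}<\beta .
\]
So at each $x\in V$ the minimum $\min_zv_z(x)$ is attained by some $z$ with $x\in R_z$. This minimum is therefore stable on $V$. Its level is nonnegative, so $u[V,s_\rho,b_0]\le b_0+\frac45K^2h$. By Lemma~\ref{lem:couple}, $\max Z_V\le ta\theta^\zeta$ outside a further event of probability $o(1)$.
\end{proof}

\subsection{Regularity of the odometer}
Let $\Lambda=\Lambda_L$. Let $s$ be deterministic, with $\psi=G_\Lambda(s-\rho)$ satisfying $\|\psi-b_0\|_\Lambda\le b_0/4$. Put
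\[
w=\frac{u[\Lambda,s,0]-\psi}a,\qquad w[R,\beta]=\frac{u[R,s,\lceil\psi+a\beta\rceil]-\psi}a .
\]
From now on we measure lengths in units of $L$. When $R$ is a closed cube, $H_R$ and $u[R,\cdot,\cdot]$ refer to its interior sites.

Fix a large integer $J$, and take as origin a site at distance more than $2^{-J}$ from $\Lambda^c$. Let $Q_j=[-2^{-j},2^{-j}]^d$ and $\mathcal I=\{3J,\dots,4J\}$. Let $\mathcal P_j$ be the set of affine functions $2^{-j\zeta}(n_0+2^jn\cdot x)$ with $(n_0,n)\in\Z^{d+1}$. A \emph{chain} is a sequence $(P_j,e_j)_{j\in\mathcal I}$, with $P_j\in\mathcal P_j$ and integers $e_j\ge2$, such that
\[
\|P_j\|_{Q_j}\le2^J,\qquad\|P_j-P_{j+1}\|_{Q_{j+1}}\le(e_j+e_{j+1})2^{-j\zeta}.
\]

\begin{proposition}\label{prop:reg}
For large $J$ and $L\ge L_0(J)$, the following hold with probability at least $1-2^{-10dJ}$. We have $\|w\|\le J^2$. The function $w$ is $\zeta/4$-H\"older on $Q_{J+1}$, with a constant depending only on $J$. There is a chain with
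\[
\|w-P_j\|_{Q_j}\le e_j2^{-j\zeta}\quad(j\in\mathcal I),\qquad\sum_{j\in\mathcal I}e_j^2\le CJ .
\]
\end{proposition}

The proof needs a union bound over chains and a deterministic lemma.

\begin{lemma}\label{lem:chain}
Let $Y_j(P)$, for $j\in\mathcal I$ and $P\in\mathcal P_j$, satisfy $\E e^{c_1Y_j(P)^2}\le e^\Theta$ with $\Theta\ge1$. Suppose that the families $Y_j(\cdot)$ are independent when $j$ ranges over a residue class modulo $C_1$. With probability at least $1-2^{-11dJ}$, every chain satisfies
\[
\sum_jY_j(P_j)^2\le C\Big(\Theta J+\sum_j\log e_j\Big),\qquad C=C(c_1,C_1).
\]
\end{lemma}

\begin{proof}
For a fixed chain, H\"older's inequality gives $\P(\sum Y_j(P_j)^2>x)\le e^{C\Theta J-cx}$. At most $C^J\prod e_j^C$ chains share a given sequence $(e_j)$. Sum over these and then over $(e_j)$.
\end{proof}

Let $\mathcal R$ be the family of cubes $x+[-r,r]^d$ with $r\in\{2^i/L:i\ge0\}$ and $x\in r\Z^d$. Join two cubes if one contains the other and has twice its radius. This graph has bounded degree, and intersecting cubes of equal radius are at bounded distance in it. Write $\mathrm d$ for the graph distance, and put
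\[
q=2^{3\zeta/4},\qquad e(R)=r^{-\zeta}\min_{P\text{ affine}}\|w-P\|_R .
\]

\begin{lemma}\label{lem:peak}
There is $K_0$ such that the following holds for any lattice function $w$. Let $R\in\mathcal R$ have centre $x_R$, radius $r$ and $t=e(R)>0$. Suppose that $e(R')\le2q^{\mathrm d(R,R')}t$ for all $R'\in\mathcal R$ inside the concentric cube $8K_0R$. Then some $R'\in\mathcal R$ inside $K_0R$, of radius at least $r/K_0$, satisfies
\[
\|w-H_{R'}w\|\ge tr^\zeta/K_0 .
\]
If $rL>K_0$, it can be chosen at distance at least $r/K_0$ from the origin. Moreover, if $P$ attains $e(R)$, then $\tilde w=(w-P)(x_R+r\,\cdot)/(tr^\zeta)$ has $C^{\zeta/4}$ norm at most $C$ on $[-K_0,K_0]^d$.
\end{lemma}

\begin{proof}
Compare the best affine approximations on nested cubes. Going up from $R$ gives $|\tilde w(x)|\le C(1+|x|)^{7/4}$ on $[-K_0,K_0]^d$, with $C$ independent of $K_0$. Going down, within a bounded set the approximation error at radius $2^{-i}$ is $O(2^{-i\zeta/4})$. This gives local H\"older bounds that do not depend on $K_0$, and proves the last claim.

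If no $K_0$ works, take counterexamples with $K_0\to\infty$, and a locally uniform limit of the functions $\tilde w$. If $rL$ stays bounded, the limit is discrete harmonic on a whole lattice. If $rL\to\infty$, it is continuous and harmonic off at most one point, and hence harmonic everywhere, as $d\ge2$. In both cases it grows subquadratically, so it is affine. But its distance from the affine functions on $[-1,1]^d$ is one.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reg}]
By \eqref{eq:local} and \eqref{eq:exp}, $\|w\|\le J^2$ outside an event of probability $Ce^{-cJ^2}$. Assume this bound. Rounding best approximations gives a chain with $e_j=\lceil e(Q_j)\rceil+2$ and $\|w-P_j\|_{Q_j}\le e_j2^{-j\zeta}$. For $j\in\mathcal I$ put
\[
F_j=\max_{R\in\mathcal R,\ R\subset Q_J}q^{-\mathrm d(R,Q_j)}\big(2^J\dist(R,\partial Q_J)\big)^\zeta e(R)\ \ge\ \tfrac12e(Q_j).
\]

\emph{A large $F_j$ has a witness.} Suppose that $F_j\ge2$. Let $R$ be a maximiser, with radius $r$, and put $D=\mathrm d(R,Q_j)$ and $t=\lfloor e(R)\rfloor$. Then $t\ge q^DF_j/2$ and $t\ge2$. The smallest cube $Q_m$ containing $R$ has $|m-j|\le D+C$.

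If $\dist(R,\partial Q_J)\le16K_0r$, then $m\le J+C$, so $F_j\le Cq^{-2J}2^{J\zeta}J^2<2$. This is excluded, and therefore $R$ satisfies the hypothesis of Lemma~\ref{lem:peak}. Let $R'$ be the cube it provides.

By the H\"older bound and the Arzel\`a--Ascoli theorem, on $K_0R$ we have $\beta^-\le w\le\beta^+$ with $\beta^+-\beta^-\le tr^\zeta/(2K_0)$. Here each $\beta^\pm$ has the form
\[
\beta=P+tr^\zeta f\big((\cdot-x_R)/r\big),\qquad P\in\mathcal P_{\log_2(1/r)},
\]
with $f$ in a fixed finite set. Since $w[R',\beta^-]\le w\le w[R',\beta^+]$ on $R'$, one of the two satisfies
\begin{equation}\label{eq:test}
\big\|w[R',\beta]-H_{R'}\beta\big\|_{R'}\ge tr^\zeta/(2K_0).
\end{equation}
Call $(R,R',P,f,t)$ a \emph{test} of strength $t$, and say that it \emph{fails} if \eqref{eq:test} holds. We only consider tests that can arise in this way. They have $tr^\zeta\le J^2$, $\|\beta\|_{R'}\le2J^2$ and $t\ge q^D\ge(2^{-4J}/r)^{3\zeta/4}$.

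\emph{Strong tests.} The last inequality gives $tr^\zeta\ge2^{-3J}L^{-\zeta/4}$, and $r^\gamma\ge\frac12t^{-1/2}$ for large $L$. By \eqref{eq:local} and \eqref{eq:exp}, a test fails with probability at most $2e^{-c\sqrt t}+e^{-L^c}$. There are at most $L^C$ tests in all, and at most $t^C$ of each strength $t\ge q^J$. So with probability at least $1-2^{-11dJ}$ no test of strength $t\ge q^J$ fails. Assume this too. Then $F_j\le2q^J$, so $e(R)\le C_Jr^{-3\zeta/4}$ for cubes in $\frac34Q_J$. This gives the H\"older bound.

\emph{The remaining tests.} Now $D\le J$, so $r\ge2^{-5J}$ and $R'$ lies in the annulus $\{c2^{-m}\le|x|\le C2^{-m}\}$. Let $i$ be the element of $\mathcal I$ nearest to $m$, so that $|i-j|\le D+C$. For $m'$ between $i$ and $m$ we have $e(Q_{m'})\le2q^{D+C}F_j\le Ct$. Hence
\[
\mathrm d(R,Q_i)\le C\log t,\qquad\|P-P_i\|_R\le t^C2^{-i\zeta}.
\]
So, given $(i,P_i,t)$, the test belongs to a deterministic list of at most $t^C$ tests. Let $Y_i(P_i)$ be the largest $t<q^J$ for which a test in this list fails, or $0$ if there is none.

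By \eqref{eq:local} and Proposition~\ref{prop:tails}(b), $\E e^{cY_i(P)^2}\le C$ for large $L$. Distant values of $i$ use disjoint annuli, so Lemma~\ref{lem:chain} applies. Finally, $F_j\le2+C\max_iq^{-|i-j|}Y_i(P_i)$, and so
\[
\sum_je_j^2\le CJ+C\sum_iY_i(P_i)^2\le CJ+C\sum_j\log e_j .
\]
Absorbing the last sum into the left side finishes the proof.
\end{proof}

\subsection{Concentration of averages}
Fix a nonnegative $\mu\in C_c((0,1)^d)$ and write $[f]=L^{-d}\sum_{x\in\Lambda}\mu(x)f(x)$. In this subsection constants may depend on $\mu$. Let $\cl$ be the projection of $\R$ onto $[-1,1]$.

\begin{proposition}\label{prop:conc}
For every $m\in\R$, we have $\Var\big(\cl([Z_\Lambda]/a-m)\big)\to0$.
\end{proposition}

We first state two general lemmas. Let $f$ be a bounded measurable function on a finite product of probability spaces. To \emph{sort} a coordinate is to replace it by a uniform variable $y\in(0,1)$, and to replace $f$ by its conditional $y$-quantile given the other coordinates. Let $f^*$ be the result of sorting all coordinates in a fixed order.

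\begin{lemma}\label{lem:sort}
The function $f^*$ has the law of $f$, and $(f+x)^*=f^*+x$ for $x\in\R$. If $T$ is a product of measure-preserving maps of the factors, then $(f\circ T)^*=f^*$. If $\omega^1,\dots,\omega^k$ are obtained from $\omega^0$ by independently resampling a set $B$ of coordinates, and $y^0,\dots,y^k$ likewise, then
\[
\E\max_{0\le i\le k}f_i^*(y^i)\le\E\max_{0\le i\le k}f_i(\omega^i)
\]
for any $f_0,\dots,f_k$. In particular $\|f_0^*-f_1^*\|_{L^1}\le\|f_0-f_1\|_{L^1}$.
\end{lemma}

\begin{proof}
Sorting one coordinate preserves the law and commutes with adding constants. It removes the factor of $T$ acting on that coordinate, and commutes with the other factors. For the inequality, sort one coordinate and condition on all the others. If it lies in $B$, the $k+1$ variables are independent and keep their laws. If not, they keep their laws and become comonotone. The probability that their maximum exceeds $x$ is then the largest of the individual probabilities, which is its least possible value. The last claim is the case $B=\emptyset$, $k=1$.
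\end{proof}

\begin{lemma}\label{lem:clt}
Let $\Sigma=\sum_lX_l$ be a finite sum of independent, bounded, centred variables, and let $\Sigma^0,\dots,\Sigma^k$ be independent copies, $k\ge2$. For every $\epsilon>0$,
\[
(\log k)\Var\Sigma\le C\,\E\big(\max_i\Sigma^i-\Sigma^0\big)^2+C_k\Big(\epsilon^2+\sum_l\E(|X_l|-\epsilon)_+^2\Big).
\]
\end{lemma}

\begin{proof}
Project each $X_l$ onto $[-\epsilon,\epsilon]$ and recentre. The change in $\Sigma$ has second moment at most the last sum, so we may assume $|X_l|\le2\epsilon$. If $\Var\Sigma\le C_k\epsilon^2$ there is nothing to prove. Otherwise, by the Berry--Esseen theorem, the expectation is at least half of its Gaussian value, and that value is at least $c(\log k)\Var\Sigma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conc}]
We fix $M$, then $k$, then $J$, each large in terms of the preceding ones, and let $L\to\infty$. Unmarked constants depend on none of them.

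\smallskip\emph{Step 1: coordinates.} A \emph{$j$-block} is one of the $2^{jd}$ dyadic subcubes of $\Lambda$ of side $2^{-j}$. Call a $J$-block \emph{outer} if it is within distance $2\cdot2^{-J}$ of $\Lambda^c$. For $j\ge J$, let $\mathcal B_j$ be the set of $j$-blocks not contained in outer ones. The \emph{atoms} are the outer blocks and the members of $\mathcal B_{5J}$.

To each atom $\alpha$ we attach a configuration $\chi\ge0$, its \emph{dose}, with $\|G_\Lambda\chi\|\le C_Ja$. For $\alpha\in\mathcal B_{5J}$, it consists of $\lceil2^{-5Jd/2}aL^{d-2}\rceil$ particles in $\alpha$; a typical uniform placement has the required bound. For outer $\alpha$, it consists of $\lceil a\rceil$ particles at each site of $\Lambda$ that is adjacent to $\Lambda^c$ and within $4\cdot2^{-J}$ of $\alpha$. The number $\kappa=[G_\Lambda\chi]/a$ satisfies, respectively,
\begin{equation}\label{eq:kappa}
0\le\kappa\le C2^{-5Jd/2},\qquad0\le\kappa\le C2^{-J(d-1)}.
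\end{equation}

\smallskip\emph{Step 2: adding a dose shifts the stacks.} For each dose $\chi$, move its particles out of $\Lambda$ with auxiliary stacks, ignoring the marks. Let $\bar h$ be their odometer and $\bar\M$ the noise of these stacks. As in the proof of \eqref{eq:err1}, with high probability $\|\bar h-G_\Lambda\chi\|$ and all the $\|G_\Lambda\bar\M_\alpha(\bar h)\|$ are at most $a^{2/3}$. Fix such a realisation. The function
\[
\varepsilon_{\alpha,\chi}=\M_\alpha(\bar h)-\bar\M_\alpha(\bar h)
\]
is integer-valued and supported on $\alpha^+$. It depends only on the true stacks in $\alpha$ below $\bar h$, and
\begin{equation}\label{eq:shift}
\chi+\Delta_\omega\bar h=\sum_\alpha\varepsilon_{\alpha,\chi}\qquad\text{on }\Lambda .
\end{equation}

We absorb the right side by an extra randomisation. For each pair $(\alpha,\chi)$, take an i.i.d.\ sequence of copies of $\varepsilon_{\alpha,\chi}$, and a counter $\nu_{\alpha,\chi}$ uniform on $\{0,\dots,\lfloor\log L\rfloor\}$, all independent of each other and of the stacks. Let $\xi_\alpha$ be the sum, over all $\chi$, of the first $\nu_{\alpha,\chi}$ copies. By \eqref{eq:mart}, $\|G_\Lambda\xi_\alpha\|=o(a)$ with probability $1-o(1)$. The \emph{coordinate} of $\alpha$ consists of its stacks, sequences and counters.

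Put $s=s_\rho-b_0\Delta\1_\Lambda+\sum_\alpha\xi_\alpha$. For a dose $\chi$ and $n\in\N_0$ put
\[
u(n)=u[\Lambda,s+n\chi,0],\qquad W(n)=\cl\big([u(n)-b_0]/a-n\kappa-m\big).
\]
The linear solution is $b_0+nG_\Lambda\chi+o(a)$. By Lemma~\ref{lem:couple}, applied conditionally on the $\xi_\alpha$, it suffices to bound the variance of $W(0)$, or equivalently that of
\[
F:=W(0)^* .
\]

Let $T$ act on each coordinate as follows: remove the stacks below $\bar h$, put the resulting $\varepsilon_{\alpha,\chi}$ at the front of its sequence, and increase $\nu_{\alpha,\chi}$ cyclically by one. This is a product of measure-preserving maps. With probability $1-o(1)$, no counter returns to zero and $u(n+1)\ge\bar h$. Then \eqref{eq:shift} gives $u(n+1)=\bar h+u(n)\circ T$. Hence $W(n+1)-W(n)\circ T\to0$ in $L^1$, and Lemma~\ref{lem:sort} gives
\begin{equation}\label{eq:inv}
\|W(n)^*-F\|_{L^1}\to0\qquad\text{for every dose and every fixed }n .
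\end{equation}
The variable $U(n)=W(n)+n\kappa$ is the projection of $[u(n)-b_0]/a-m$ onto $[n\kappa-1,n\kappa+1]$. So it is a nondecreasing function of $u(n)$ and $n$. Its increments $\partial U(n)=U(n+1)-U(n)$ are nonnegative and have mean $\kappa+o(1)$.

\smallskip\emph{Step 3: removing doses compensates for resampling.} A superscript $i\ge1$ denotes a copy in which the atoms in a block $B$ are resampled. Let $B^+\cap\Lambda\subset Q\subset\Lambda$ and $n'\le n$, and let $v$ be stable on $Q$ in copy $i$ with $n'$ doses. Then
\begin{equation}\label{eq:glue}
v\ge u(n)\text{ on }\partial Q,\quad v\le u(n)\text{ on }B^+\cap\Lambda\qquad\Longrightarrow\qquad u^i(n')\le u(n).
\end{equation}
Indeed, consider the function equal to $v\wedge u(n)$ on $Q$ and to $u(n)$ elsewhere. It is stable in copy $i$, because resampling does not affect stability outside $B^+$.

Fix $\alpha\in\mathcal B_{5J}$ with its dose $\chi$, and take a site of $\alpha$ as origin. Let $B_j$ be the $j$-block containing $\alpha$. Let $\mathcal I_\alpha$ be the set of $j\in\mathcal I$ for which $\alpha$ lies in the cube concentric with $B_j$ and of half its side. For these $j$ we have $\frac18Q_j\subset B_j$ and $B_j^+\subset\frac78Q_j$. For each $j\in\mathcal I_\alpha$, take $k$ copies in which $B_j$ is resampled, independently over copies and over $j$.

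Put $S=2^{2dJ}$ and fix $n\in[S,3S]$. Condition on the $\xi$'s of all copies, assuming that their potentials are $o(a)$, and let $\psi$ be the linear solution for $u(n)$. Put
\[
D_j(t)=\big\lceil C_3t\,2^{(5J-j)d/2}\big\rceil\le S,\qquad t=1,\dots,2^J .
\]
The Green's function of $Q_j$ is at least $c(2^{-j}L)^{2-d}$ on $\frac78Q_j\times\frac78Q_j$. So we can choose $C_3$ such that $D_j(t)G_{Q_j}\chi\ge4ta2^{-j\zeta}$ on $B_j^+$.

Let $P\in\mathcal P_j$ with $\|P\|_{Q_j}\le2^J$. Call $(j,P,t)$ \emph{bad} if, for some $1\le i\le k$, the function
\[
u^i\big[Q_j,\ s^i+(n-D_j(t))\chi,\ \lceil\psi+aP+ta2^{-j\zeta}\rceil\big]
\]
exceeds $\psi+aP-ta2^{-j\zeta}$ somewhere on $B_j^+$. Its linear solution is at most $\psi+aP-3ta2^{-j\zeta}+o(a)$ there. By Lemma~\ref{lem:couple} and Proposition~\ref{prop:tails}(c), for large $L$ the triple is bad with probability at most $kC_Me^{-Mt^2}$. Let $Y_j(P)$ be the largest bad $t$, or $0$ if there is none. Jensen's inequality gives
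\[
\E e^{Y_j(P)^2}\le\big(\E e^{MY_j(P)^2/2}\big)^{2/M}\le(kC_M)^{2/M}\le e^\Theta,\qquad\Theta:=\frac{4\log k}M\ge1 .
\]
The family $Y_j(\cdot)$ depends only on the original stacks in $Q_j\setminus B_j$ and on the stacks resampled for $j$. So Lemma~\ref{lem:chain} applies.

Take the chain that Proposition~\ref{prop:reg} gives for $u(n)$, and put $t_j(n)=\max\{e_j,Y_j(P_j)+1\}$. Use \eqref{eq:glue} and a union bound over $n$. We obtain an event $\mathcal G$ with $\P(\mathcal G^c)\le2^{-7dJ}$ on which, for all $n\in[S,3S]$ and $j\in\mathcal I_\alpha$ and all $k$ copies for $j$,
\begin{equation}\label{eq:comp}
U^i(n-D_{j,n})\le U(n),\qquad D_{j,n}:=D_j(t_j(n)),\qquad\sum_{j\in\mathcal I_\alpha}t_j(n)^2\le C\Theta J .
\end{equation}

\smallskip\emph{Step 4: resampling has a small effect on $F$.} Let $0\le l\le S$ and $S\le n_0<2S$. On $\mathcal G$, apply \eqref{eq:comp} at the first $n\ge n_0$ with $n-D_{j,n}\ge n_0-l$. This gives
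\[
\Big(\max_{i\ge1}U^i(n_0-l)-U(n_0)\Big)_+\le\sum_{n=n_0}^{3S}\1\{n-n_0+l<D_{j,n}\}\,\partial U(n).
\]
The left side equals $(\max_{i\ge1}W^i(n_0-l)-l\kappa-W(n_0))_+$, which is always at most $2$.

For a block $B$, let $F^0=F,F^1,\dots,F^k$ be the values of $F$ with the coordinates in $B$ resampled, and put $\Omega_B=\max_iF^i-F^0\in[0,2]$. Take expectations, use Lemma~\ref{lem:sort} and \eqref{eq:inv}, and average over $n_0$. For large $L$ we get
\begin{equation}\label{eq:piv}
\E(\Omega_{B_j}-l\kappa)_+\le\frac1S\sum_{n=S}^{3S}\E\big[\1_{\mathcal G}(D_{j,n}-l)_+\,\partial U(n)\big]+3\cdot2^{-7dJ}.
\end{equation}
For $x\in[0,2]$ we have $x^2\le2\kappa\sum_{l<S}(x-l\kappa)_++2(x-S\kappa)_+$. Since $S\kappa\le1$, it follows that
\[
\E\Omega_{B_j}^2\le\frac{2\kappa}S\sum_{n=S}^{3S}\E\big[\1_{\mathcal G}D_{j,n}^2\,\partial U(n)\big]+C2^{-7dJ}.
\]
On $\mathcal G$ we have $\sum_j2^{jd}D_{j,n}^2\le C2^{5Jd}\Theta J$. This bound is deterministic, so the correlation between $D_{j,n}$ and $\partial U(n)$ does not matter. With \eqref{eq:kappa} we obtain $\sum_{j\in\mathcal I_\alpha}2^{jd}\E\Omega_{B_j}^2\le C\Theta J$. A fraction $2^{-d}$ of the atoms of each $B\in\mathcal B_j$ have $j\in\mathcal I_\alpha$. Averaging over $\alpha$ therefore gives
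\begin{equation}\label{eq:energy}
\sum_{j\in\mathcal I}\sum_{B\in\mathcal B_j}\E\Omega_B^2\le C\Theta J .
\end{equation}
Also $t_j(n)\le C\sqrt{\Theta J}$ on $\mathcal G$. So \eqref{eq:piv} gives, for all $j\in\mathcal I$ and $B\in\mathcal B_j$,
\begin{equation}\label{eq:lind}
\E(\Omega_B-\epsilon_j)_+\le3\cdot2^{-7dJ},\qquad\epsilon_j:=C\sqrt{\Theta J}\,2^{-jd/2}.
\end{equation}

\smallskip\emph{Step 5: outer blocks.} Write $\E_B$ and $\Var_B$ for integration over the coordinates in $B$, so that $\E\Var_BF=\E(F^1-F^0)_+^2$. Let $B$ be outer, with dose $\chi$, and let $Q$ be the set of sites of $\Lambda$ within $8\cdot2^{-J}$ of $B$. A walk from $B^+\cap\Lambda$ meets the support of $\chi$ before leaving $Q$ with probability at least $c$. So $G_Q\chi\ge ca$ there.

Put $n=\lceil4J^2/c\rceil$, let $\psi$ be the linear solution for $u(n)$, and take $v=u^1[Q,s^1,\lceil\psi+aJ^2\rceil\1_\Lambda]$. By \eqref{eq:local} and \eqref{eq:exp}, the hypotheses of \eqref{eq:glue} hold with $n'=0$, outside an event of probability $Ce^{-cJ^2}$. Then $W^1(0)\le W(n)+n\kappa$. By Lemma~\ref{lem:sort} and \eqref{eq:inv}, $\E(F^1-F^0-n\kappa)_+\le Ce^{-cJ^2}$. There are at most $C2^{J(d-1)}$ outer blocks, so \eqref{eq:kappa} gives
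\begin{equation}\label{eq:outer}
\sum_{B\text{ outer}}\E\Var_BF\le CJ^42^{-J(d-1)}.
\end{equation}

\smallskip\emph{Step 6: a scale at which $F$ is additive.} Put $\mathcal E(j)=\sum_{B\in\mathcal B_j}\E\Var_BF$. Let $F=\sum_{\mathcal S}F_{\mathcal S}$ be the orthogonal Efron--Stein decomposition over sets of atoms \cite{ES}. Then
\[
\mathcal E(j)=\sum_{\mathcal S}\E[F_{\mathcal S}^2]\ \#\{B\in\mathcal B_j:B\text{ meets }\mathcal S\},
\]
which is nondecreasing in $j$. By \eqref{eq:energy}, $\mathcal E(j)\le C\Theta$ for $j\le7J/2$. Put $h=\lceil\sqrt J\rceil$. By averaging, some $j\in[3J,13J/4]$ satisfies both
\[
\sum_{B\in\mathcal B_j}\E\Omega_B^2\le C\Theta,\qquad\mathcal E(j+h)-\mathcal E(j)\le C\Theta/\sqrt J .
\]
For $B\in\mathcal B_j$ write
\[
F-\E_BF=\sum_{B'}X_{B'}+\mathrm{Rem}_B,\qquad X_{B'}=\E_{B\setminus B'}F-\E_BF,
\]
where $B'$ runs over the $(j+h)$-blocks in $B$. The remainder collects the terms $F_{\mathcal S}$ for which $\mathcal S$ meets at least two of these blocks. Hence $\sum_B\E\,\mathrm{Rem}_B^2\le\mathcal E(j+h)-\mathcal E(j)$.

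Given the coordinates outside $B$, the $X_{B'}$ are independent and centred. Each is a conditional expectation of the change in $F$ when $B'$ is resampled. So Jensen's inequality and \eqref{eq:lind} give $\E(|X_{B'}|-\epsilon_{j+h})_+^2\le C2^{-7dJ}$. Apply Lemma~\ref{lem:clt} conditionally and sum over $B$:
\[
(\log k)\,\mathcal E(j)\le C\Theta+C_k\big(\Theta J^{-1/2}+\Theta J2^{-hd}+2^{-3dJ}\big).
\]
Recall that $\Theta=4(\log k)/M$. By the Efron--Stein inequality and \eqref{eq:outer}, $\Var F\le C/M$ once $J$ and $L$ are large. The variance in the proposition does not involve $M$, $k$ or $J$, so it tends to zero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:end}
Take $s=s_\rho-b_0\Delta\1_\Lambda$, so that $w-Z_\Lambda/a\to0$ in probability. Any compact subset of $(0,1)^d$ is covered, for large $J$, by $C2^{dJ}$ translates of $Q_{J+1}$ to which Proposition~\ref{prop:reg} applies. So along a subsequence $w$ converges in law, locally uniformly, to a continuous function $w_\infty$. By Proposition~\ref{prop:conc}, each $\int\mu w_\infty$ is almost surely constant. Hence $w_\infty$ is deterministic.

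Let $V$ lie in the central cube of side $1/2$, and let $\epsilon>0$. With probability $1-o(1)$,
\[
w[V,w_\infty-\epsilon]\le w\le w[V,w_\infty+\epsilon]\qquad\text{on }V.
\]
Apply Lemma~\ref{lem:couple} to both sides and let $\epsilon\to0$. We get, uniformly in $V$,
\[
\big\|Z_V/a-(w_\infty-H_Vw_\infty)\big\|\to0\qquad\text{in probability}.
\]
The law of $Z_V$ is covariant under translations. Therefore $w_\infty(\cdot+z)-w_\infty$ is harmonic in the central cube of side $1/3$ for every small $z$. So $\frac1{2d}\nabla^2w_\infty$ equals a constant $c_*$ there, and $w_\infty$ is smooth there. For $V$ in the central cube of side $1/4$, it follows that $w_\infty-H_Vw_\infty=-c_*L^{-2}G_V1+o(1)$.

Put $\rho'=\rho+c_*aL^{-2}$ and $Z_V'=G_V(\rho'-\eta)$. We have shown that $\|Z'_V\|/a\to0$ in probability, uniformly over sets of size at most $L/4$. Apply Lemma~\ref{lem:coarse} with $\rho'$, $r=L$, $K=4$ and $h=xa/\tau$, where $\tau$ is so large that none of its products is empty. For every $x>0$ we get $\P(xa\le\|Z_V'\|\le2xa)\to0$, uniformly over sets of size at most $L$.

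Since $\|Z_V'-Z_V\|\le C|c_*|a$, Proposition~\ref{prop:tails}(a) provides uniform integrability, and $\max_V\E e^{2\|Z_V'\|/a}\to1$. Thus $a(L)\le a/2$ for large $L$. This contradicts $a=a(L)$, so the assumption of Subsection~\ref{sec:record} is false. Finally, $\rho_*\in[0,1]$ because $0\le\eta\le1$.\qed

\subsection{Proof of Theorem~\ref{thm:var}}
From now on $\rho=\rho_*$ and lengths are in lattice units. For $r$ a power of two, let $\mathcal V(r)$ be the supremum of $\Var\langle\mu,Z_R\rangle$ over boxes $R$ of size at most $r$ and functions $\mu:R\to[0,1]$ supported on sites adjacent to $R^c$. The choice $\mu=-\Delta\1_R$ gives the variance of the number of particles, so it suffices to bound $\mathcal V$.

Fix such $R$ and $\mu$, and a large power of two $K$. Put $t=r^{\zeta-\delta/2}$ and $s=s_\rho-2d\lceil5t\rceil\Delta\1_R$. Let $u=u[R,s,0]$, with linear solution $\psi$. Split $\mu=\sum_i\mu_i$ along a grid of cubes of side $r/K$. At most $CK^{d-1}$ terms are nonzero. Let $R_i$ be the intersection of $R$ with the $i$th cube enlarged three times, and put
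\[
u_i^\pm=u\big[R_i,s,\lceil\psi\pm t\rceil\1_R\big].
\]
Apply Lemma~\ref{lem:couple} to $u$ and to each $u_i^\pm$, with conditionally independent couplings, and let $\Sigma^\pm=\sum_i\langle\mu_i,Z_{R_i}^\pm\rangle$. These two sums have the same mean. In each of them, every term is independent of all but $C$ of the others. Hence $\Var\Sigma^\pm\le CK^{d-1}\mathcal V(4r/K)$.

By Theorem~\ref{thm:main} and Lemma~\ref{lem:couple}, the following hold with probability $1-C_Kr^{-100}$.
\begin{itemize}
\item All these odometers equal their versions $\tilde u$.
\item We have $\|u-\psi\|\le t$, and hence $u_i^-\le u\le u_i^+$ on $R_i$.
\item The terms $\langle\mu,\err\rangle$ and $\langle\mu_i,\err_i^\pm\rangle$ are at most $\sqrt{tr^{d-1}}\log r$ in absolute value. Here we use \eqref{eq:err2} and $G_R\mu\le2d$.
\end{itemize}
The linear solution for $u_i^\pm$ differs from $\psi$ by at most $(t+1)H_{R_i}\1_R$. By gambler's ruin, this is at most $CKt/r$ on the support of $\mu_i$. Therefore, on the above event,
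\[
\Sigma^--E\le\langle\mu,Z_R\rangle\le\Sigma^++E,\qquad E=C_K\big(tr^{d-2}+\sqrt{tr^{d-1}}\log r\big).
\]
Since $d\ge2$, we have $E^2\le C_Kr^{d-\delta/4}$. All the variables are bounded by $Cr^{d+2}$, so
\[
\mathcal V(r)\le CK^{d-1}\mathcal V(4r/K)+C_Kr^{d-\delta/4}.
\]
Choose $K$ with $CK^{d-1}(4/K)^{d-\delta/4}\le1/2$. Induction gives $\mathcal V(r)\le Cr^{d-\delta/4}$.\qed

\subsection{Proof of Theorem~\ref{thm:comp}}
Put $A=\|G_V(s-\rho_*)\|$ and $t=(n^{\zeta-\delta}+\sqrt A)\log^2n$. We may assume that $n$ is large. By minimality, $v\le G_V(s-\rho_*)+A\le2A$. Each estimate below holds with probability $1-Cn^{-10}$.

For the lower bound, let $V'=\{v>0\}$, so that $v=G_{V'}(s-\rho_*)$. Lemma~\ref{lem:couple}, with $2A+t$ in place of $A$, and Theorem~\ref{thm:main} give
\[
u\ge u[V',s,0]\ge v+Z_{V'}+\err\ge v-2t .
\]

For the upper bound, let $f=\rho_*-s-\Delta v\ge0$, and let $\xi(x)$, $x\in V$, be independent Poisson variables with means $f(x)$. Since $G_Vf\le3A$ and $G_V(x,y)\le C\log n$, Bernstein's inequality gives $\|G_V(\xi-f)\|\le t/2$. The linear solution for $u[V,s+\xi,\lceil t\rceil]$ is $v+\lceil t\rceil+G_V(\xi-f)\ge t/2$. By \eqref{eq:local} with $z=t/4$ and Theorem~\ref{thm:main}, we get $u\le u[V,s+\xi,\lceil t\rceil]\le v+3t$.\qed

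\subsection{Proof of Theorem~\ref{thm:limit}}
Write $G=G_{\Lambda_n}$ and $X_n=n^{-\zeta}G(s-\E s)$. The sine expansion of $G$ gives
\[
\sum_y\big(G(x,y)-G(x',y)\big)^2\le Cn^{2\zeta}\big(|x-x'|/n\big)^{1/2}.
\]
By Rosenthal's inequality and Kolmogorov's criterion, $X_n$ is tight for the uniform norm, with limits vanishing on the boundary. The central limit theorem for its sine coefficients identifies the limit as $2d\sigma\,\Xi$.

Let $\psi=G(s-\rho_*)=\epsilon_nG1+n^\zeta X_n$. The divisible odometer satisfies $\psi\le v\le\psi+\|\psi_-\|$. Since $\epsilon_n\gg n^{-d/2}$, the nonnegative function $n^{-\zeta}\epsilon_nG1$ tends to infinity locally uniformly in the interior. Near the boundary $X_n$ is small, so $n^{-\zeta}\|\psi_-\|\to0$ in probability.

The upper bound on $\epsilon_n$ gives $n^{-\zeta}\|\psi\|^{1/2}\log^2n\to0$ in probability. Theorem~\ref{thm:comp}, applied conditionally on $s$, now shows that $n^{-\zeta}\|u_n-\psi\|\to0$ in probability.\qed

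\end{document}
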